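\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lind}{ld}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hilb}{Hilb}

\newcommand{\mm}{\mathfrak m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}
\newcommand{\ovl}{\overline}
\newcommand{\nr}[1]{\lVert #1\rVert}

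\title{Growth of Betti numbers over Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avramov asked whether the Betti numbers $\beta_n$ of a module over a local ring always grow either polynomially or exponentially, and whether $\beta_n^{1/n}$ always converges. We answer both questions affirmatively for all finitely generated modules over all commutative Koszul algebras, in any characteristic. For a module of infinite projective dimension, we show that $\lambda=\lim \beta_n^{1/n}$ exists, that $-1/\lambda$ is a root of the $h$-polynomial of the algebra, and that $\beta_n/\lambda^n$ grows at most polynomially. If the root is simple, then $\beta_n/\lambda^n$ lies between two positive constants. In particular, only finitely many growth rates occur over a given Koszul algebra. For modules of finite linearity defect, constraints of this kind come from the rationality theorem of Herzog and Iyengar. Our result needs no hypothesis on the linearity defect, and applies also when the Poincar\'e series is irrational. The proof rests on an inequality between the ranks and the homology of minimal complexes, which stays valid beyond the radius of convergence of the Poincar\'e series of the residue field.
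\end{abstract}

\maketitle

\section{Introduction}
\label{sect_intro}

Over a singular local ring $(R,\mm,k)$, most finitely generated modules $M$ have infinite minimal free resolutions. One of the first things one would like to know about such a resolution is how fast the Betti numbers $\beta_n^R(M)=\dim_k\Tor^R_n(M,k)$ grow. Koszul algebras are a natural place to study this, since graded modules over them have finite regularity by a theorem of Avramov and Eisenbud \cite{AE92}. Write $P^R_M(t)=\sum_n\beta_n^R(M)t^n$ for the Poincar\'e series of $M$, and $h_A(t)=(1-t)^{\dim A}\Hilb_A(t)$ for the \emph{$h$-polynomial} of a standard graded algebra $A$. When the linear part of the minimal resolution of $M$ is eventually exact, that is, when the \emph{linearity defect} $\lind_RM$ is finite, the growth is controlled by the following result.

\begin{thm}[{Herzog and Iyengar \cite[Proposition 1.8]{HIy}}]
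\label{thm_HIy}
Let $(R,\mm)$ be a noetherian local ring and $A=\gr_\mm(R)$. If $M$ is a finitely generated $R$-module with $\lind_RM<\infty$, then $h_A(-t)P^R_M(t)$ is a polynomial.
\end{thm}

This is a main reason for the interest in \emph{absolutely Koszul} rings, over which all finitely generated modules have finite linearity defect; see \cite{CINR,HIy}. For instance, Kien and Nguyen \cite{KN} proved that a Koszul local ring with $\mm^2$ principal is absolutely Koszul, and they point out that little is known about the classification of such rings in general. This approach cannot reach all Koszul algebras. Roos \cite{Roos} found Koszul algebras over which the Poincar\'e series of modules have no common denominator, and can even be irrational.

Without rationality, even the coarsest features of a Betti sequence are hard to control. Recall that the \emph{curvature} of $M$ is $\curv_RM=\limsup_n\beta_n^R(M)^{1/n}$.

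\begin{quest}[{Avramov, see \cite{Avr92} and \cite[Section 4.3]{Avr98}}]
\label{quest_Avr}
Let $M$ be a finitely generated module over a noetherian local ring $R$.
\begin{enumerate}[\quad \rm (1)]
\item If $\curv_RM\le 1$, are the Betti numbers of $M$ bounded by a polynomial? In other words, is growth strictly between polynomial and exponential impossible?
\item Does the limit of $\beta_n^R(M)^{1/n}$ exist?
\end{enumerate}
\end{quest}

Polynomial or exponential growth has been established in the following situations, among others.
\begin{enumerate}
\item $M$ is the residue field, or more generally a nonzero module of the form $\mm N$; see \cite{Avr96} and \cite[Sections 4.2 and 8.2]{Avr98}. For the topological counterpart, see \cite{FHT}.
\item $\mm^3=0$ \cite{Les}, or $R$ is Cohen--Macaulay of small multiplicity \cite{GP}.
\item $R$ has codepth at most $3$ \cite{Avr89}, or $R$ is generalized Golod \cite{Avr94,Sun}.
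\end{enumerate}
For recent work on growth problems, see also \cite{Kim}. To our knowledge, neither part of Question \ref{quest_Avr} was known for Koszul algebras in general. Our main result answers both parts for them, and locates the possible values of the curvature.

\begin{thm}[= Theorem \ref{thm_main}]
\label{thm_main_intro}
Let $A$ be a commutative standard graded Koszul algebra over a field, and let $R$ be a noetherian local ring whose completion is isomorphic to the completion of $A$ at its graded maximal ideal. Let $M$ be a finitely generated $R$-module of infinite projective dimension, and put $\beta_n=\beta_n^R(M)$.
\begin{enumerate}[\quad \rm (1)]
\item The limit $\lambda=\lim_n\beta_n^{1/n}$ exists, and $-1/\lambda$ is a root of $h_A(t)$.
\item If $m$ is the multiplicity of this root, then $\sum_{i=0}^n\beta_i\lambda^{-i}=O(n^m)$.
\item If $m=1$, then there are constants $0<c\le C$ with $c\lambda^n\le\beta_n\le C\lambda^n$ for all $n$.
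\end{enumerate}
\end{thm}

The module $M$ need not be graded, and the field is arbitrary. The theorem says that the denominator in Theorem \ref{thm_HIy} governs the growth of \emph{every} module over a Koszul algebra, whether or not its Poincar\'e series is rational. The exponent $m$ in (2) cannot be lowered; see Example \ref{ex_sharp}.

\begin{cor}[See Corollary \ref{cor_dichotomy}]
Over a Koszul algebra, the Betti numbers of a finitely generated module are either bounded by a polynomial or grow exponentially. The curvature takes only finitely many values.
\end{cor}

The same conclusions hold for Bass numbers, and over every local ring that has a local homomorphism of finite flat dimension to a ring as in Theorem \ref{thm_main_intro}; see Corollary \ref{cor_extend}. We do not settle Question \ref{quest_Avr} for arbitrary local rings, nor for all local rings whose tangent cone is Koszul.

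The proof of Theorem \ref{thm_main_intro} has three steps:
\begin{enumerate}
\item \textbf{Step 1}: For any local ring $R$, we introduce a function $t\mapsto\delta_t(R)$ on $(0,1]$, the \emph{homological density}, and show that it vanishes at the reciprocal of the curvature of every module of infinite projective dimension.
\item \textbf{Step 2}: For a Koszul algebra, we bound $\delta_t(R)$ from below by $|h_A(-t)|$. Together with Step 1, this gives (1) and (2).
\item \textbf{Step 3}: We prove a Lipschitz estimate for the density of modules, and deduce (3).
\end{enumerate}

The number $\delta_t(R)$ in Step 1 measures how small the homology of a bounded minimal free complex can be in comparison with its ranks, when degree $i$ is counted with weight $t^i$. A segment of a minimal resolution has homology only at its two ends. So if $\delta_t(R)>0$, the sum of the numbers $\beta_it^i$ over any interval is controlled by the first and the last term. This forces $\beta_it^i$ to grow or to decay exponentially, and neither can happen at $t=1/\curv_RM$.

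Step 2 is the core of the paper. It amounts to the following inequality, in which $K$ is the Koszul complex on a minimal generating set of $\mm$.

\begin{thm}[= Theorem \ref{thm_Koszul}]
\label{thm_Koszul_intro}
Let $A$ and $R$ be as in Theorem \ref{thm_main_intro}, let $e=\dim_kA_1$, and put $\chi(t)=(1+t)^e\Hilb_A(-t)$. For every bounded minimal complex $Y$ of finitely generated free $R$-modules and every real number $0<t\le1$, we have
\[
|\chi(t)|\sum_i(\rk Y_i)\,t^i\ \le\ \sum_i\ell\bigl(H_i(K\ot_RY)\bigr)\,t^i.
\]
\end{thm}

For small $t$ this is a standard change of rings estimate, because $1/\chi(t)=P^R_k(t)/(1+t)^e$. The new point is that it persists after $P^R_k(t)$ has ceased to converge. To prove it, we replace the resolution of $k$ by a finite stage $T$ of Tate's construction. Such a stage is acyclic in a range long enough to untwist $Y$, while its ranks grow only polynomially. The homology of $T$ is unknown, but the Koszul property gives a lower bound for it by an Euler characteristic.

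Finite stages of Tate's construction are a classical tool; they appear in the definition of generalized Golod rings \cite{Avr94}, and are analogous to the Postnikov fibers used in \cite{FHT}. Our normalization of homology is modeled on L\"uck's approximation of $L^2$-Betti numbers \cite{Luck}. Euler characteristics evaluated beyond the radius of convergence of a growth series also occur in the weighted $L^2$-cohomology of Coxeter groups \cite{DDJO}. No result on $L^2$-invariants is used here.

\medskip
\noindent\textbf{Organization.} Section \ref{sect_prelim} collects notation and two elementary estimates. Homological density is introduced in Section \ref{sect_density}, where Step 1 is carried out. Section \ref{sect_Koszul} proves Theorem \ref{thm_Koszul_intro}, and Section \ref{sect_simple} treats simple roots. In Section \ref{sect_general} we complete the proof of Theorem \ref{thm_main_intro} and derive its consequences, including one on the vanishing of Tor. The last section lists some questions that remain.

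\section{Preliminaries}
\label{sect_prelim}

Throughout, $(R,\mm,k)$ is a commutative noetherian local ring of embedding dimension $e$, and $K$ is the Koszul complex on a minimal generating set of $\mm$. Unadorned tensor products are over $R$, and $\Sigma$ is the shift of complexes. Except where Tate's construction is concerned, modules are finitely generated, and a \emph{bounded complex} is a bounded complex of such modules. Exact triangles are taken in the derived category of $R$.

For a bounded complex $X$, the modules $H_i(K\ot X)$ have finite length. For a real number $t>0$ we set
\[
\nr{X}_t=\sum_i\ell\bigl(H_i(K\ot X)\bigr)\,t^i.
\]
This depends only on the quasi-isomorphism class of $X$, and $\nr{\Sigma X}_t=t\nr{X}_t$. If $N$ is a module, then $K\ot N$ lies in degrees $0,\ldots,e$, so $\nr{N}_t\le\nr{N}_1$ for $t\le1$.

A \emph{test complex} is a nonzero bounded complex $Y$ of free modules with $\partial Y\subseteq\mm Y$. We write $P_Y(t)=\sum_i(\rk Y_i)t^i$. If $Y$ and $Y'$ are test complexes, then so is $Y\ot Y'$, and $P_{Y\ot Y'}=P_YP_{Y'}$. The symbols $Y_{\le b}$, $Y_{\ge a}$ and $Y_{[a,b]}$ denote brutal truncations.

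\begin{lem}
\label{lem_norm}
\begin{enumerate}[\quad \rm (1)]
\item If $X'\to X\to X''\to$ is an exact triangle of bounded complexes, then $\nr{X}_t\le\nr{X'}_t+\nr{X''}_t$.
\item If $X$ is a bounded complex and $Y$ is a test complex, then
\[
\ell\bigl(H_j(K\ot X\ot Y)\bigr)\le\sum_p(\rk Y_p)\,\ell\bigl(H_{j-p}(K\ot X)\bigr)\quad\text{for all $j$.}
\]
In particular, $\nr{X\ot Y}_t\le\nr{X}_tP_Y(t)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) comes from the long exact homology sequence. For (2), apply the same sequence repeatedly to the filtration of $Y$ by the subcomplexes $Y_{\le p}$.
\end{proof}

Let $M$ be a module with minimal free resolution $F$ and syzygies $\Omega^n=\Omega^nM$. For $0\le a\le b$ there is an exact triangle
\begin{equation}
\label{eq_triangle}
\Sigma^b\Omega^{b+1}\to F_{[a,b]}\to\Sigma^a\Omega^a\to.
\end{equation}
We need to compare the two ends of this triangle with the Betti numbers. Bounds on consecutive Betti numbers go back to Ramras \cite{Ram}. We claim no novelty for the next lemma, and prove it in the form that we use.

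\begin{lem}
\label{lem_ends}
There is a constant $C_0\ge1$, depending only on $R$, with the following property. For every module $M$, with Betti numbers $\beta_n$ and syzygies $\Omega^n$, and every $n\ge n_0:=2e+2$, we have
\[
\nr{\Omega^n}_1\le C_0\beta_n\qquad\text{and}\qquad\beta_{n+1}\le\nr{\Omega^{n+1}}_1\le C_0\beta_n.
\]
\end{lem}
\begin{proof}
Let $r=\depth R\le e$, let $\ovl R$ be the quotient of $R$ by a maximal regular sequence, and put $\ovl F=F\ot\ovl R$. The socle $\mathfrak s$ of $\ovl R$ is nonzero. It has finite length, so by Krull's intersection theorem $\mathfrak s\cap\mm^q\ovl R=0$ for some $q$.

For $n>r$ the complex $\ovl F$ is exact in degree $n$. By minimality, $\mathfrak s\ovl F_n$ consists of cycles, so it lies in $B=\partial(\ovl F_{n+1})$. It meets $\mm^qB\subseteq\mm^q\ovl F_n$ trivially, and therefore embeds into $B/\mm^qB$. Comparing lengths gives
\begin{equation}
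\label{eq_lower}
\beta_n\le\ell(R/\mm^q)\,\beta_{n+1}\qquad\text{for $n>r$.}
\end{equation}

Now let $n\ge2e+1$, and consider the triangle $F_{\le n}\to M\to\Sigma^{n+1}\Omega^{n+1}\to$. As $K\ot M$ vanishes in degrees above $e$, the module $H_i(K\ot\Omega^{n+1})$ embeds into $H_{n+i}(K\ot F_{\le n})$ for every $i\ge0$. By Lemma \ref{lem_norm}(2),
\[
\nr{\Omega^{n+1}}_1\le\nr{R}_1\,(\beta_{n-e}+\cdots+\beta_n).
\]
Since $n-e>r$, the right side is at most $C_1\beta_n$ by \eqref{eq_lower}, where $C_1$ depends only on $R$. For $n\ge2e+2$ this also yields $\nr{\Omega^n}_1\le C_1\beta_{n-1}\le C_1\ell(R/\mm^q)\beta_n$. Finally, $\beta_{n+1}$ is the length of $H_0(K\ot\Omega^{n+1})$.
\end{proof}

In particular, if $M$ has infinite projective dimension, then the radius of convergence $\rho=1/\curv_RM$ of $P^R_M(t)$ satisfies $0<\rho\le1$. The next lemma is a discrete form of a familiar criterion for exponential dichotomy.

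\begin{lem}
\label{lem_sequence}
Let $(x_i)_{i\ge n_0}$ be positive real numbers. Assume that for some $L>1$,
\[
\sum_{i=a}^bx_i\le L(x_a+x_b)\qquad\text{whenever $n_0\le a\le b$.}
\]
\begin{enumerate}[\quad \rm (1)]
\item If $\sum x_i<\infty$, then $\limsup_n x_n^{1/n}<1$.
\item If $\sum x_i=\infty$, then $\liminf_n x_n^{1/n}>1$, and $x_a\le2Lx_b$ for all $b\ge a\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $s_a=\sum_{i\ge a}x_i$. Letting $b\to\infty$ gives $s_a\le Lx_a=L(s_a-s_{a+1})$. Hence $s_{a+1}\le(1-1/L)s_a$, and $x_a\le s_a$ decays exponentially.

(2) Put $\sigma_b=\sum_{i=n_0}^bx_i$. We have $\sigma_b\le Lx_{n_0}+Lx_b$ and $\sigma_b\to\infty$, so for large $b$,
\[
\sigma_b\le2Lx_b=2L(\sigma_b-\sigma_{b-1}).
\]
Thus $\sigma_b$ grows exponentially, and so does $x_b\ge\sigma_b/2L$. Moreover $x_a\le\sigma_b\le2Lx_b$ for $n_0\le a\le b$.
\end{proof}

We close this section by recalling Tate's construction \cite{Tate} in the graded setting; see \cite[Section 6.3]{Avr98}. Let $A$ be a standard graded $k$-algebra. The \emph{acyclic closure} of $k$ over $A$ is a differential graded (dg) algebra $A\langle Z\rangle$, where $Z=Z_1\sqcup Z_2\sqcup\cdots$. Here $Z_i$ is a finite set of variables of homological degree $i$, which are exterior for odd $i$ and divided power variables for even $i$. Each variable also has an internal degree, which the differential preserves. We use three facts.
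\begin{enumerate}[\quad \rm (T1)]
\item $A\langle Z_1\rangle$ is the Koszul complex on a basis of $A_1$.
\item For $s\ge1$, the dg subalgebra $T=A\langle Z_1,\ldots,Z_s\rangle$ has $H_0(T)=k$ and $H_i(T)=0$ for $0<i<s$.
\item $A\langle Z\rangle$ is the minimal graded free resolution of $k$ over $A$.
\end{enumerate}
The first two hold by construction. The third is a theorem of Gulliksen \cite{Gul} and Schoeller \cite{Sch}; see \cite[Theorem 6.3.5]{Avr98}. The algebra $A$ is \emph{Koszul} if the minimal resolution of $k$ is linear. In that case (T3) shows that every variable in $Z_i$ has internal degree $i$.

\section{Homological density}
\label{sect_density}

In this section $R$ is an arbitrary noetherian local ring.

\begin{dfn}
Let $X$ be a bounded complex and $0<t\le1$. The \emph{homological density} of $X$ at $t$ is
\[
\delta_t(X)=\inf_Y\frac{\nr{X\ot Y}_t}{P_Y(t)},
\]
where $Y$ runs through all test complexes.
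\end{dfn}

The main result of the section shows that the single function $\delta_t(R)$ constrains the Betti numbers of all modules.

\begin{thm}
\label{thm_density}
Let $M$ be a module of infinite projective dimension with Betti numbers $\beta_n$, and let $\rho=1/\curv_RM$.
\begin{enumerate}[\quad \rm (1)]
\item For $0<t<\rho$, we have $\delta_t(R)P^R_M(t)\le\delta_t(M)\le\nr{M}_1$.
\item $\delta_\rho(R)=0$.
\item If $\rho<t\le1$ and $\delta_t(R)>0$, then there is a constant $L$ such that $\beta_at^a\le L\beta_bt^b$ for all $b\ge a\gg0$.
\end{enumerate}
\end{thm}

First we record the formal properties of density.

\begin{lem}
\label{lem_density}
Let $0<t\le1$.
\begin{enumerate}[\quad \rm (1)]
\item $\delta_t(X)\le\nr{X}_t$ and $\delta_t(\Sigma X)=t\,\delta_t(X)$ for every bounded complex $X$.
\item If $X'\to X\to X''\to$ is an exact triangle of bounded complexes, then $\delta_t(X)\le\delta_t(X')+\delta_t(X'')$.
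\item $\delta_t(Y)=\delta_t(R)P_Y(t)$ for every test complex $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For the inequality, take the test complex $R$. The equality is clear.

(2) Let $Y',Y''$ be test complexes and $Y=Y'\ot Y''$. By Lemma \ref{lem_norm},
\[
\nr{X\ot Y}_t\le\nr{X'\ot Y'}_t\,P_{Y''}(t)+\nr{X''\ot Y''}_t\,P_{Y'}(t).
\]
Divide by $P_Y(t)=P_{Y'}(t)P_{Y''}(t)$, and take the infimum over $Y'$ and $Y''$.

(3) For each test complex $Y'$ we have
\[
\delta_t(R)P_Y(t)P_{Y'}(t)\le\nr{Y\ot Y'}_t\le P_Y(t)\nr{Y'}_t.
\]
The first inequality holds because $Y\ot Y'$ is a test complex, and the second is Lemma \ref{lem_norm}(2). Divide by $P_{Y'}(t)$, and take the infimum over $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_density}]
Let $F$ be the minimal free resolution of $M$. Each $F_{[a,b]}$ with $0\le a\le b$ is a test complex.

(1) Apply Lemma \ref{lem_density} to the triangle \eqref{eq_triangle} with $a=0$ and $b\ge n_0$. With Lemma \ref{lem_ends} we obtain
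\[
\delta_t(R)\sum_{i=0}^b\beta_it^i=\delta_t(F_{[0,b]})\le\delta_t(M)+t^b\nr{\Omega^{b+1}}_t\le\delta_t(M)+C_0\beta_bt^b.
\]
As $t<\rho$, the last term tends to $0$ when $b\to\infty$. Also $\delta_t(M)\le\nr{M}_t\le\nr{M}_1$.

(2) and (3). For $0<t\le1$ and $n_0\le a\le b$, the same lemmas give
\[
\delta_t(R)\sum_{i=a}^b\beta_it^i\le t^a\nr{\Omega^a}_t+t^b\nr{\Omega^{b+1}}_t\le C_0(\beta_at^a+\beta_bt^b).
\]
So if $\delta_t(R)>0$, Lemma \ref{lem_sequence} applies to $x_i=\beta_it^i$. For $t=\rho$ we have $\limsup_n x_n^{1/n}=1$, which contradicts both alternatives of that lemma. This proves (2). For $t>\rho$ the series $\sum x_i$ diverges, and Lemma \ref{lem_sequence}(2) gives (3).
\end{proof}

\section{Homological density of Koszul algebras}
\label{sect_Koszul}

Let $A$ be a standard graded Koszul $k$-algebra, and let $\wh A$ be its completion at the graded maximal ideal $A_+$. Let $R$ be a noetherian local ring with $\wh R\cong\wh A$, so that $e=\dim_kA_1$. Consider the polynomial
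\[
\chi(t)=(1+t)^e\Hilb_A(-t)=(1+t)^{e-\dim A}\,h_A(-t).
\]

\begin{thm}
\label{thm_Koszul}
For every test complex $Y$ over $R$ and every $0<t\le1$, we have
\[
|\chi(t)|\,P_Y(t)\le\nr{Y}_t.
\]
Equivalently, $\delta_t(R)\ge|\chi(t)|$. In particular, $\delta_t(R)\ge|h_A(-t)|$.
\end{thm}

Neither $P_Y(t)$ nor $\nr{Y}_t$ changes under completion. So for the rest of this section we assume that $R=\wh A$.

Fix an integer $s\ge1$, and put
\[
T^A=A\langle Z_1,\ldots,Z_s\rangle,\qquad T=T^A\ot_AR.
\]
Each $H_i(T^A)$ is a finitely generated module over $H_0(T^A)=k$. Since $R$ is flat over $A$, it follows that $H_i(T)\cong H_i(T^A)$ is a finite dimensional $k$-vector space. By (T1), $T$ is a free module over $K$, with basis the divided power monomials in $Z_2\cup\cdots\cup Z_s$. The generating series of this basis by homological degree is
\[
V(t)=\prod_{\substack{2\le i\le s\\ i\text{ odd}}}(1+t^i)^{|Z_i|}\prod_{\substack{2\le i\le s\\ i\text{ even}}}(1-t^i)^{-|Z_i|}.
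\]
As $s$ is finite, $V(t)$ converges for $0<t<1$. We also put
\[
W(t)=\sum_i\ell\bigl(H_i(T)\bigr)\,t^i.
\]
We will compute the homology of $T\ot Y$ exactly, bound it from above, and then bound $W(t)$ from below.

\begin{lem}
\label{lem_untwist}
Let $Y$ be a test complex lying in degrees $a,\ldots,b$, where $b-a<s$. Then the dg $T$-module $T\ot Y$ has a $T$-basis consisting of cycles, with $\rk Y_i$ elements in degree $i$. Consequently
\[
\sum_j\ell\bigl(H_j(T\ot Y)\bigr)\,t^j=P_Y(t)\,W(t).
\]
\end{lem}
\begin{proof}
We construct such a basis for $T\ot Y_{\le i}$ by induction on $i$. For $i=a$, any basis of $Y_a$ will do.

Let $a<i\le b$, and assume that $U=T\ot Y_{\le i-1}$ has a basis of the required kind. Then $U$ is a direct sum of shifts of $T$, and
\[
H_{i-1}(U)\cong\bigoplus_{j=a}^{i-1}H_{i-1-j}(T)^{\rk Y_j}=k^{\rk Y_{i-1}}
\]
by (T2), since $i-1-a<s$. The augmentation $T\to k$ induces a morphism
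\[
U\to k\ot_TU=k\ot Y_{\le i-1}
\]
to a complex with zero differential. It takes our $T$-basis of $U$ to a $k$-basis, so it is bijective on $H_{i-1}$.

Let $f$ be an element of a basis of $Y_i$. The cycle $1\ot\partial f\in U_{i-1}$ maps to zero in $k\ot Y_{\le i-1}$, because $Y$ is minimal. Hence $1\ot\partial f=\partial w_f$ for some $w_f\in U_i$. The elements $1\ot f-w_f$ are cycles of degree $i$, and together with the basis of $U$ they form a $T$-basis of $T\ot Y_{\le i}$.
\end{proof}

\begin{lem}
\label{lem_upper}
For every test complex $Y$ and every $0<t<1$, we have
\[
\sum_j\ell\bigl(H_j(T\ot Y)\bigr)\,t^j\le\nr{Y}_t\,V(t).
\]
In particular, $W(t)$ converges for $0<t<1$.
\end{lem}
\begin{proof}
Let $T^{(p)}$ be the $K$-submodule of $T$ spanned by the basis monomials of homological degree at most $p$. The differential of a monomial of degree $p$ lies in $T^{(p-1)}$. Hence $T^{(p)}$ is a subcomplex, and $T^{(p)}/T^{(p-1)}$ is a direct sum of $v_p$ copies of $\Sigma^pK$, where $V(t)=\sum_pv_pt^p$. The induced filtration of $T\ot Y$ is finite in each degree, so
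\[
\ell\bigl(H_j(T\ot Y)\bigr)\le\sum_pv_p\,\ell\bigl(H_{j-p}(K\ot Y)\bigr).
\]
Multiply by $t^j$ and sum over $j$. For the last assertion, take $Y=R$.
\end{proof}

The Koszul property enters only in the following lemma.

\begin{lem}
\label{lem_Euler}
For $0<t<1$, we have $|\chi(t)|\,V(t)\le W(t)$.
\end{lem}
\begin{proof}
Let $r_i$ be the rank of the free $A$-module $T^A_i$, so that $\sum_ir_it^i=(1+t)^eV(t)$. Since $A$ is Koszul, every variable has equal homological and internal degrees. Therefore $T^A_i=A(-i)^{r_i}$.

The part of $T^A$ of internal degree $j$ is thus a finite complex of vector spaces. It lies in homological degrees $0\le i\le j$, and its term in degree $i$ has dimension $r_i\dim_kA_{j-i}$. Its Euler characteristic gives
\[
\sum_{i=0}^j(-1)^{j-i}\dim_kH_i(T^A)_j=\sum_{i=0}^j(-1)^{j-i}\,r_i\dim_kA_{j-i}.
\]
Multiplying by $t^j$ and summing, we get an identity of formal power series
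\begin{equation}
\label{eq_Euler}
\sum_{i\le j}(-1)^{j-i}\dim_kH_i(T^A)_j\,t^j=\Hilb_A(-t)(1+t)^eV(t)=\chi(t)V(t).
\end{equation}
Now let $0<t<1$. For $i\le j$ we have $t^j\le t^i$, so
\[
\sum_{i\le j}\dim_kH_i(T^A)_j\,t^j\le\sum_i\dim_kH_i(T^A)\,t^i=W(t)<\infty.
\]
Hence the left side of \eqref{eq_Euler} converges absolutely, and its absolute value is at most $W(t)$. The right side is the product of a polynomial and a convergent series. The inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Koszul}]
Let $Y$ lie in degrees $a,\ldots,b$, and choose $s>b-a$. For $0<t<1$, Lemmas \ref{lem_Euler}, \ref{lem_untwist} and \ref{lem_upper} give, in this order,
\[
|\chi(t)|\,V(t)P_Y(t)\le W(t)P_Y(t)=\sum_j\ell\bigl(H_j(T\ot Y)\bigr)\,t^j\le\nr{Y}_t\,V(t).
\]
Divide by the positive real number $V(t)$. The resulting inequality no longer involves $s$, and it extends to $t=1$ by continuity. The last assertion holds because $e\ge\dim A$.
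\end{proof}

\section{Theorem \ref{thm_main_intro} in the case of a simple root}
\label{sect_simple}

In this section $R$ is again an arbitrary noetherian local ring. We show that if the density vanishes only to first order at $\rho$, then the Betti numbers are determined up to constant factors.

\begin{thm}
\label{thm_simple}
Let $M$ be a module of infinite projective dimension with Betti numbers $\beta_n$, and let $\rho=1/\curv_RM$. Assume that for some $c_0>0$ we have $\delta_t(R)\ge c_0(\rho-t)$ for all $t<\rho$ sufficiently close to $\rho$. Then there are constants $0<c\le C$ such that $c\le\beta_n\rho^n\le C$ for all $n\ge0$.
\end{thm}

The proof needs a Lipschitz estimate for the density of a module. To pass from one weight to another, we average over the truncations of a test complex.

\begin{lem}
\label{lem_Lipschitz}
Let $N$ be a module, and let $0<\rho\le1$ and $0<u<1$. Then
\[
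\delta_{u\rho}(N)\le\delta_\rho(N)+(e+1)(1-u)\nr{N}_1.
\]
\end{lem}
\begin{proof}
Put $t=u\rho$. Let $Y$ be a test complex, and write $y_p=\rk Y_p$ and $\eta_j=\ell(H_j(K\ot N\ot Y))$. For $a\in\ZZ$, we estimate the homology of $K\ot N\ot Y_{\ge a}$.

It vanishes in degrees $j<a$. In degrees $j>a+e$ it agrees with the homology of $K\ot N\ot Y$, because the subcomplex $K\ot N\ot Y_{\le a-1}$ lies in degrees at most $a+e-1$. In degrees $a\le j\le a+e$ we use Lemma \ref{lem_norm}(2), where only the indices $a\le p\le a+e$ contribute. Since $Y_{\ge a}$ is zero or a test complex, we obtain
\begin{equation}
\label{eq_trunc}
\delta_t(N)\sum_{p\ge a}y_pt^p\le\nr{N\ot Y_{\ge a}}_t\le\sum_{j\ge a}\eta_jt^j+\nr{N}_1\sum_{p=a}^{a+e}y_pt^p.
\end{equation}
Put $w_a=(1-u)u^{-a}$. For every $p\in\ZZ$ we have
\[
\sum_{a\le p}w_a=u^{-p},\qquad\sum_{a=p-e}^pw_a=(1-u^{e+1})u^{-p}.
\]
Multiply \eqref{eq_trunc} by $w_a$ and sum over all $a\in\ZZ$. As $t^pu^{-p}=\rho^p$, the result is
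\[
\delta_t(N)P_Y(\rho)\le\nr{N\ot Y}_\rho+(1-u^{e+1})\nr{N}_1P_Y(\rho).
\]
Divide by $P_Y(\rho)$, take the infimum over $Y$, and note that $1-u^{e+1}\le(e+1)(1-u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_simple}]
Put $\gamma_n=\beta_n\rho^n$ and $\kappa=\delta_\rho(M)$. Let $F$ be the minimal free resolution of $M$, with syzygies $\Omega^n$. Since all $\gamma_n$ are positive, it suffices to bound them for $n\ge n_0$.

\textsf{Step 1:} \emph{A quantity that does not depend on $n$.} By Theorem \ref{thm_density}(2) and Lemma \ref{lem_density}(3), every test complex has density zero at $\rho$. Apply Lemma \ref{lem_density}(2) to the triangle $F_{\le n-1}\to M\to\Sigma^n\Omega^n\to$ and to its rotation. This gives
\begin{equation}
\label{eq_kappa}
\rho^n\delta_\rho(\Omega^n)=\kappa\qquad\text{for all $n\ge1$.}
\end{equation}

\textsf{Step 2:} \emph{The basic inequality.} For $0<u<1$, put $S_n(u)=\sum_{i\ge n}\gamma_iu^{i-n}$, a convergent series. The module $\Omega^n$ has the same curvature as $M$, and $\rho^nP^R_{\Omega^n}(u\rho)=S_n(u)$. So for $n\ge n_0$, Theorem \ref{thm_density}(1), Lemma \ref{lem_Lipschitz}, \eqref{eq_kappa} and Lemma \ref{lem_ends} yield
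\[
\delta_{u\rho}(R)\,S_n(u)\le\rho^n\delta_{u\rho}(\Omega^n)\le\kappa+(e+1)C_0(1-u)\gamma_n.
\]
By hypothesis, $\delta_{u\rho}(R)\ge c_0\rho(1-u)$ for $u$ close to $1$. Hence there are $L>1$ and $0<u_0<1$ such that
\begin{equation}
\label{eq_basic}
S_n(u)\le\frac{L\kappa}{1-u}+L\gamma_n\qquad\text{for all $n\ge n_0$ and $u_0\le u<1$.}
\end{equation}

\textsf{Step 3:} \emph{The lower bound.} Suppose that $\kappa=0$. Letting $u\to1$ in \eqref{eq_basic} gives $\sum_{i\ge n}\gamma_i\le L\gamma_n$ for all $n\ge n_0$. By Lemma \ref{lem_sequence}(1), $\limsup_n\gamma_n^{1/n}<1$, contrary to the choice of $\rho$. Therefore $\kappa>0$. By \eqref{eq_kappa} and Lemma \ref{lem_ends},
\[
\kappa\le\rho^n\nr{\Omega^n}_1\le C_0\gamma_n\qquad\text{for $n\ge n_0$.}
\]

\textsf{Step 4:} \emph{The upper bound.} Fix $u$ with $\max\{u_0,1-1/L\}<u<1$. For $n\ge n_0$, inequality \eqref{eq_basic} gives
\[
u\,S_{n+1}(u)=S_n(u)-\gamma_n\le\Bigl(1-\frac1L\Bigr)S_n(u)+\frac{\kappa}{1-u}.
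\]
Since $(1-1/L)/u<1$, the sequence $S_n(u)$ is bounded. So is $\gamma_n\le S_n(u)$.
\end{proof}

\section{Theorem \ref{thm_main_intro} in general}
\label{sect_general}

Throughout this section, $A$ is a standard graded Koszul algebra over a field, and $R$ is a noetherian local ring with $\wh R\cong\wh A$. For example, $R$ may be the localization of $A$ at $A_+$. Localizing does not change the Betti numbers of a graded $A$-module, so the results cover graded modules as well.

\begin{thm}
\label{thm_main}
Let $M$ be an $R$-module of infinite projective dimension, with Betti numbers $\beta_n$.
\begin{enumerate}[\quad \rm (1)]
\item The limit $\lambda=\lim_n\beta_n^{1/n}$ exists, and $-1/\lambda$ is a root of $h_A(t)$.
\item If $m$ is the multiplicity of this root, then $\sum_{i=0}^n\beta_i\lambda^{-i}=O(n^m)$.
\item If $m=1$, then there are constants $0<c\le C$ with $c\lambda^n\le\beta_n\le C\lambda^n$ for all $n$.
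\end{enumerate}
\end{thm}
\begin{proof}
Let $\lambda=\curv_RM$ and $\rho=1/\lambda\in(0,1]$.

(1) Theorems \ref{thm_Koszul} and \ref{thm_density}(2) give $|h_A(-\rho)|\le\delta_\rho(R)=0$. So $-1/\lambda$ is a root of $h_A$.

It remains to show that $\liminf_n\beta_n^{1/n}\ge\lambda$. If $\lambda=1$, this holds because $\beta_n\ge1$. Suppose that $\lambda>1$. For all but finitely many $t\in(\rho,1]$ we have $h_A(-t)\ne0$, and hence $\delta_t(R)>0$. For such $t$, Theorem \ref{thm_density}(3) with $a$ fixed shows that $\beta_bt^b$ is bounded away from zero. Thus $\liminf_n\beta_n^{1/n}\ge1/t$. Now let $t$ decrease to $\rho$.

(2) There is $c_0>0$ such that, for all $t<\rho$ close to $\rho$,
\begin{equation}
\label{eq_order}
\delta_t(R)\ge|h_A(-t)|\ge c_0(\rho-t)^m.
\end{equation}
By Theorem \ref{thm_density}(1), $P^R_M(t)\le\nr{M}_1\,c_0^{-1}(\rho-t)^{-m}$ for these $t$. Take $t=\rho(1-1/n)$ with $n$ large. Since $(1-1/n)^i\ge1/4$ for $0\le i\le n$, we get
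\[
\sum_{i=0}^n\beta_i\rho^i\le4P^R_M(t)\le4\nr{M}_1\,c_0^{-1}\rho^{-m}n^m.
\]

(3) When $m=1$, inequality \eqref{eq_order} is the hypothesis of Theorem \ref{thm_simple}.
\end{proof}

\begin{cor}
\label{cor_dichotomy}
Let $M$ be an $R$-module of infinite projective dimension, with Betti numbers $\beta_n$. Exactly one of the following holds.
\begin{enumerate}[\quad \rm (a)]
\item $\curv_RM=1$. In this case $-1$ is a root of $h_A$, of multiplicity $m$ say, and $\beta_n=O(n^m)$. If $m=1$, the Betti numbers are bounded.
\item $\curv_RM>1$. In this case there is an integer $q\ge1$ such that $\beta_{n+q}\ge2\beta_n$ for all $n\gg0$.
\end{enumerate}
Moreover, the modules of infinite projective dimension have at most $\deg h_A$ different curvatures. If $h_A$ has only one root in $[-1,0)$, not counting multiplicity, then they all have the same curvature as $k$.
\end{cor}
\begin{proof}
Only the inequality in (b) does not follow at once from Theorem \ref{thm_main}. Choose $t$ with $1/\curv_RM<t<1$ and $h_A(-t)\ne0$. Theorems \ref{thm_Koszul} and \ref{thm_density}(3) give a constant $L$ with $\beta_{n+q}\ge L^{-1}t^{-q}\beta_n$ for all $n\gg0$ and all $q\ge0$. Take $q$ with $t^{-q}\ge2L$.
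\end{proof}

\begin{ex}
\label{ex_sharp}
Let $B_n=k[x_1,\ldots,x_n]/(x_1,\ldots,x_n)^2$ and $A=B_{n_1}\ot_k\cdots\ot_kB_{n_r}$. This is a Koszul algebra with $h_A(t)=\prod_i(1+n_it)$. By Theorem \ref{thm_main}, every nonfree $A$-module has curvature in $\{n_1,\ldots,n_r\}$.

For $J\subseteq\{1,\ldots,r\}$, the quotient of $A$ by the variables of the factors indexed by $J$ has Poincar\'e series $\prod_{i\in J}(1-n_it)^{-1}$. So each $n_i$ occurs as a curvature. Taking $J=\{i:n_i=\lambda\}$ shows that the exponent in Theorem \ref{thm_main}(2) is attained, and that (3) fails for multiple roots.
\end{ex}

The results extend at no cost to complexes, to Bass numbers, and to some rings that are not graded.

\begin{cor}
\label{cor_extend}
The conclusions of Theorem \ref{thm_main} and the alternative of Corollary \ref{cor_dichotomy} hold, for $n\gg0$, for each of the following sequences, provided that it is not eventually zero:
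\begin{enumerate}[\quad \rm (1)]
\item the Betti numbers of a complex of $R$-modules with bounded, finitely generated homology;
\item the Bass numbers of an $R$-module;
\item the Betti numbers of a module over a noetherian local ring $Q$ that has a local homomorphism $Q\to R$ of finite flat dimension. This includes the case $R=Q/(\boldsymbol x)$ for a regular sequence $\boldsymbol x$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) If $F$ is a minimal free resolution of the complex, then for large $a$ the truncation $F_{\ge a}$ is a shift of the minimal free resolution of a module. The conclusions are insensitive to a shift of the index.

(2) We may assume that $R$ is complete. Let $D$ be a normalized dualizing complex, and put $M^\dagger=\mathbf R\!\Hom_R(M,D)$. Biduality and adjunction give $\mathbf R\!\Hom_R(k,M)\simeq\Hom_k(k\ot^{\mathbf L}M^\dagger,k)$. So the Bass numbers of $M$ are the Betti numbers of $M^\dagger$, and (1) applies.

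(3) If $F$ is the minimal free resolution of a $Q$-module, then $F\ot_QR$ is a minimal complex with the same ranks and with bounded, finitely generated homology. Again (1) applies.
\end{proof}

The two-sided bound for simple roots has a consequence for the vanishing of homology.

\begin{cor}
\label{cor_Tor}
Assume that all roots of $h_A$ in $[-1,0)$ are simple. Let $M$ and $N$ be $R$-modules of infinite projective dimension with $\curv_RM=\curv_RN$. Then $\Tor^R_i(M,N)\ne0$ for infinitely many $i$. In particular, if $\Tor^R_i(M,M)=0$ for all $i\gg0$, then $M$ has finite projective dimension.
\end{cor}
\begin{proof}
Let $\lambda$ be the common curvature, and let $F$ and $G$ be the minimal free resolutions of $M$ and $N$. By Theorem \ref{thm_main}(3), the rank of $(F\ot G)_n$ lies between two positive multiples of $(n+1)\lambda^n$. If the minimal complex $F\ot G$ had bounded homology, then Corollary \ref{cor_extend}(1) would bound these ranks by a multiple of $\lambda^n$. This is a contradiction.
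\end{proof}

\begin{ex}
Let $A$ be the quotient of a polynomial ring by the $2$-minors of a generic $(a+1)\times(b+1)$ matrix. It is Koszul, and $h_A(t)=\sum_i\binom ai\binom bit^i$. Up to a fractional linear change of variable this is a Jacobi polynomial, so its roots are simple. Thus every $R$-module of infinite projective dimension has Betti numbers between two positive multiples of $\lambda^n$, where $-1/\lambda$ is one of these roots, and Corollary \ref{cor_Tor} applies.
\end{ex}

\section{Questions and remarks}

Sections \ref{sect_density} and \ref{sect_simple} hold over every local ring. Consequently, a positive answer to the next question for a ring $R$ answers both parts of Question \ref{quest_Avr} for all $R$-modules, by the proof of Theorem \ref{thm_main}.

\begin{quest}
\label{quest_density}
Let $R$ be a noetherian local ring. Is there a nonzero polynomial $p$ such that $\delta_t(R)\ge|p(t)|$ for all $0<t\le1$?
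\end{quest}

\begin{rem}
Lemmas \ref{lem_untwist} and \ref{lem_upper} remain valid for the acyclic closure of any local ring. So Question \ref{quest_density} reduces to bounding $W(t)/V(t)$ from below, uniformly in $s$. Our bound uses the internal grading and the linearity of the acyclic closure. It does not apply as it stands to a local ring that is Koszul in the sense of \cite{HIy,KN}, meaning that $\gr_\mm(R)$ is a Koszul algebra. For such a ring the Euler characteristic controls only the homology of the linear part of $T$, and terms of higher order in the differential may cancel some of it. This seems to be the natural next case.
\end{rem}

Theorem \ref{thm_main}(2) bounds partial sums sharply, but for a single Betti number it gives only $\beta_n=O(n^m\lambda^n)$. For modules of finite linearity defect, Theorem \ref{thm_HIy} gives the exponent $m-1$. We proved this exponent, and a matching lower bound, only for simple roots.

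\begin{quest}
In the setting of Theorem \ref{thm_main}, assume that $m\ge2$. Are there constants $0<c\le C$ such that $c\lambda^n\le\beta_n\le Cn^{m-1}\lambda^n$ for all $n\ge1$?
\end{quest}

\end{document}
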